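\documentclass[a4paper,10pt]{article}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{tm}{Theorem}
\newtheorem{lm}[tm]{Lemma}
\newtheorem{pr}[tm]{Proposition}
\newtheorem{cor}[tm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[tm]{Definition}
\theoremstyle{remark}
\newtheorem{rk}[tm]{Remark}

\newcommand{\dd}{\mathrm{d}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}

\numberwithin{tm}{section}
\numberwithin{equation}{section}

\begin{document}
\title{On the convergence to self-similarity\\ in the theory of weak turbulence\\ for the nonlinear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Kierkels and Vel\'azquez constructed self-similar solutions with finite energy to a quadratic kinetic equation, which formally governs the late stages of isotropic weak turbulence for the cubic Schr\"odinger equation. We prove that their profile is unique up to scaling, and we determine its behaviour at the origin. We also prove that it attracts, in total variation of the energy distribution, every weak solution with finite mass and energy whose initial datum is not purely singular. This holds both for the quadratic equation and for the full four-wave equation. For such data it confirms a conjecture of Escobedo and Vel\'azquez.
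\end{abstract}

\section{Introduction}
Weak turbulence theory describes the slow exchange of energy between weakly interacting waves by means of kinetic equations (cf.~\cite{DNPZ92}, \cite{N11}). For the cubic Schr\"odinger equation in three dimensions, an isotropic spectrum $f=f(t,x)$, with $x=|k|^2$, evolves according to
\begin{equation}\label{eq:C}
\sqrt{x}\,\partial_tf=\cC(f):=\frac12\iint W\big[(f_1+f_2)f_3f_4-(f_3+f_4)f_1f_2\big]\dd x_3\dd x_4 .
\end{equation}
Here $f_i=f(t,x_i)$, $x_1=x$, $x_1+x_2=x_3+x_4$ and $W=\min_i\sqrt{(x_i)_+}$. The particle density $G=\sqrt{x}f$ has conserved mass $M=\int G\,\dd x$ and energy $E=\int xG\,\dd x$.

Escobedo and Vel\'azquez \cite{EV15} constructed global measure-valued solutions to \eqref{eq:C}. They showed that, apart from data supported in certain lattices, solutions with finite mass converge weakly to $M\delta_0$, so that the energy escapes to infinity. They bounded the speed of this escape from above, and conjectured that it is self-similar. Keeping only those collisions that involve one particle at the origin, and taking $M=1$, they were led to
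\begin{equation}\label{eq:Q}
\begin{split}
\sqrt{x}\,\partial_tf=Q(f)&:=\Gamma(f)-2f(x)\int_0^xf(y)\dd y,\\
\Gamma(f)&:=\frac12\int_0^xf(y)f(x-y)\dd y+\int_0^\infty f(y)f(x+y)\dd y.
\end{split}
\end{equation}
Related scaling arguments go back to \cite{DNPZ92} and \cite{P92}.\\

The mathematical theory of \eqref{eq:Q} is due to Kierkels and Vel\'azquez. The main result of \cite{KV15} is that for every $E>0$ there is at least one solution with energy $E$ of the form $G=t^{-1}\Phi(x/\sqrt t)$ on $x>0$. In \cite{KV16} they proved that such profiles are smooth and have exponential tails, and they constructed further profiles with infinite energy. They also pointed out there that stability is open even for the linearized equation. The behaviour of the profiles at the origin is the subject of a conjecture of Kierkels \cite{K16}.

More recent work includes local classical solutions for three-wave interactions with a condensate \cite{E25}, results on the transfer of energy for four-wave equations \cite{ST26}, and the stability under \eqref{eq:C}, for small perturbations, of the Rayleigh-Jeans and Kolmogorov-Zakharov spectra \cite{EM26}, \cite{W26}. These spectra have infinite mass. To our knowledge, uniqueness of $\Phi$ and convergence to it have remained open, as has the validity of \eqref{eq:Q} as a description of \eqref{eq:C} for long times. These are the questions treated in this paper.

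\subsection{Preliminary definitions and notation}
As in \cite{KV15}, integrals with respect to a measure $G$ are written $\int\varphi G\,\dd x$ whether or not $G$ has a density, $\|G\|$ is the total mass, $\wedge$ and $\vee$ denote minimum and maximum, and
\[
\Delta_\varphi(x,y):=\varphi(x+y)-2\varphi(x)+\varphi(x-y).
\]
The norm of $L^p(0,\infty)$ is $\|\cdot\|_p$. For $a,b>0$ we set
\[
w_a(y):=\sqrt{1\wedge(y_+/a)},\qquad w_0(y):=\mathbf 1_{\{y>0\}},\qquad\gamma_b(x):=(\sqrt b-\sqrt x)_+ .
\]
Given a measure $G$, we always denote the density of its absolutely continuous part by $\sqrt x f$. Thus $G$ is {\em singular} if and only if $f=0$. Inequalities involving $f$ are meant almost everywhere.

\begin{df}
By $\cK$ we denote the cone of functions $g$ on $(0,\infty)$ for which $k\mapsto g(k^2)$ is convex and tends to zero at infinity. We write $E[g]:=\int_0^\infty x^{3/2}g\,\dd x$.
\end{df}
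\begin{rk}
Functions in $\cK$ are nonnegative, nonincreasing and convex. They are exactly the finite functions $g=\int\gamma_b\,\rho(\dd b)$, with $\rho$ a nonnegative measure on $(0,\infty)$. If $g,\tilde g\in\cK$ and $\eta\geq0$, then $g\vee\tilde g$ and $(g-\eta)_+$ are in $\cK$.
\end{rk}

\subsection{Notion of weak solution}
Let $a\leq b\leq c$ be the numbers $x_1,x_2,x_3\geq0$ in increasing order, and let $x_4=x_1+x_2-x_3$. For $a>0$ we have $W/\sqrt{x_1x_2x_3}=w_a(x_4)/\sqrt{bc}$.

\begin{df}\label{df:sol}
Let $G(t)$, $t\geq t_0$, be a weakly-$*$ continuous family of nonnegative measures on $[0,\infty)$, with $\|G(t)\|$ locally bounded. It is a {\em weak solution} to \eqref{eq:C} if for all $\varphi\in C^2_c([0,\infty))$
\begin{equation}\label{eq:Cw}
\frac{\dd}{\dd t}\int\varphi G\,\dd x=\frac12\iiint\frac{w_a(x_4)}{\sqrt{bc}}\big[\varphi_3+\varphi_4-\varphi_1-\varphi_2\big]G_1G_2G_3\,\dd x_1\dd x_2\dd x_3 .
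\end{equation}
It is a {\em weak solution} to \eqref{eq:Q} if for all such $\varphi$
\begin{equation}\label{eq:Qw}
\frac{\dd}{\dd t}\int\varphi G\,\dd x=\frac12\iint\frac{\Delta_\varphi(x\vee y,x\wedge y)}{\sqrt{xy}}G(x)G(y)\,\dd x\dd y .
\end{equation}
Both identities are understood after integration in time. The integrands are zero where $b=0$ and where $xy=0$ respectively.
\end{df}
Up to the factor $\frac12$, \eqref{eq:Cw} defines the weak solutions with interacting condensate of \cite{EV15}. The weak solutions of \cite{KV15} satisfy \eqref{eq:Qw}. We do not assume that weak solutions are unique.

\begin{df}
A {\em profile} is a nonnegative $\Phi\in L^1(0,\infty)$, with energy $\int x\Phi\,\dd x\in(0,\infty)$, such that for all $\varphi\in C^1([0,\infty])$
\begin{equation}\label{eq:profile}
\frac12\int_0^\infty\big(x\varphi'(x)-\varphi(x)+\varphi(0)\big)\Phi\,\dd x=\iint_{\{x>y>0\}}\frac{\Phi(x)\Phi(y)}{\sqrt{xy}}\Delta_\varphi(x,y)\,\dd x\dd y .
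\end{equation}
\end{df}
We take two facts about profiles from \cite[Props.~4.1, 4.3]{KV15}. First, there is a profile of any given energy. Second, for any profile and any $t_0>0$, adding a suitable time dependent multiple of $\delta_0$ to $t^{-1}\Phi(x/\sqrt t)$ gives a weak solution to \eqref{eq:Q} on $[t_0,\infty)$.

\subsection{Statement of main results}
\begin{tm}[Uniqueness of the profile]\label{tm:unique}
There is exactly one profile $\Phi$ with energy $1$, and $\Phi(\cdot/\sqrt E)$ is the only profile with energy $E$. Moreover $x^{-1/2}\Phi\in\cK$, and
\begin{equation}\label{eq:origin}
\lim_{x\to0}\sqrt x\,\Phi(x)=\tfrac1\pi\sqrt{6\|\Phi\|_1}.
\end{equation}
\end{tm}
Formula \eqref{eq:origin} is the finite energy case of \cite[Conj.~3]{K16}.

\begin{tm}[Convergence to self-similarity]\label{tm:main}
Let $G$ be a weak solution to \eqref{eq:Q} or to \eqref{eq:C}, with finite mass $M$ and finite energy $E$. Suppose that $G(t)$ is not singular for at least one $t$. In the case of \eqref{eq:Q} we then have
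\begin{equation}\label{eq:mainQ}
\lim_{t\to\infty}\int_{[0,\infty)}x\,\Big|G(t,x)-\frac1t\,\Phi\Big(\frac x{\sqrt{Et}}\Big)\Big|\,\dd x=0,
\end{equation}
and in the case of \eqref{eq:C} we have
\begin{equation}\label{eq:mainC}
\lim_{t\to\infty}\int_{[0,\infty)}x\,\Big|G(t,x)-\frac1{Mt}\,\Phi\Big(\frac x{\sqrt{EMt}}\Big)\Big|\,\dd x=0 .
\end{equation}
\end{tm}
\begin{rk}
The theorem covers all nonzero initial data in $L^1((1+x)\dd x)$, and it does not assume that a condensate forms. Its hypothesis is also necessary when $E>0$: if $G(t)$ is always singular, the integrals in \eqref{eq:mainQ} and \eqref{eq:mainC} equal $2E$. We do not decide whether such solutions converge in a weaker sense, and we give no rate of convergence.
\end{rk}

The proof rests on two observations. The first is a one-sided comparison principle: a convex strict subsolution that starts below a weak solution stays below it, however rough that solution is. It is proved in Section \ref{sec:comparison}, after some preparations in Section \ref{sec:basic}. The second, in Section \ref{sec:cone}, is that the vector field of \eqref{eq:Q} preserves the cone $\cK$, that is, convexity of the spectrum as a function of $|k|$. In Section \ref{sec:convergence} we consider the largest energy of a function in $\cK$ that lies below both a given solution and a self-similar one. We show that this quantity is almost monotone in time and tends to the total energy. This last step is in the spirit of Doeblin's coupling argument for Markov chains.

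\section{Basic properties of weak solutions}\label{sec:basic}
We treat both equations at once.
\begin{df}
For $\kappa>0$, a {\em $\kappa$-solution} is a family $G(t)=\tilde G(\kappa t)$, where $\tilde G$ is a weak solution to \eqref{eq:C} with mass $1/\kappa$. It satisfies \eqref{eq:Cw} with an extra factor $\kappa$ on the right. A {\em $0$-solution} is a weak solution to \eqref{eq:Q}. We always assume that the initial energy $E$ is finite, and we set $\mu:=\kappa(E\vee1)$.
\end{df}
If $G$ is a $\kappa$-solution and $\lambda,T>0$, then $G^{\lambda,T}(t,x)\dd x:=TG(Tt,\lambda x)\dd x$ is a $(\kappa\lambda/T)$-solution with energy $ET/\lambda^2$, and
\begin{equation}\label{eq:scaling}
f^{\lambda,T}(t,x)=T\sqrt\lambda\,f(Tt,\lambda x).
\end{equation}
We abbreviate $G^T:=G^{\sqrt T,T}$. This rescaling preserves $E$ and replaces $\mu$ by $\mu/\sqrt T$.

We use the symmetrization from \cite{L13} and \cite{EV15}. Set
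\[
\Xi_\varphi(a,b,c):=\frac{\Delta_\varphi(c,b-a)+w_a(a+b-c)\big[\varphi(c)+\varphi(a+b-c)-\varphi(a)-\varphi(b)\big]}{\sqrt{bc}} .
\]
Averaging over the three choices of $x_3$ among $a,b,c$ gives
\begin{equation}\label{eq:sym}
\frac{\dd}{\dd t}\int\varphi G\,\dd x=\begin{cases}\frac\kappa6\iiint\Xi_\varphi(a,b,c)\,G_1G_2G_3\,\dd x_1\dd x_2\dd x_3&\text{if }\kappa>0,\\[3pt]\frac12\iint\Xi_\varphi(0,x\wedge y,x\vee y)\,G(x)G(y)\,\dd x\dd y&\text{if }\kappa=0.\end{cases}
\end{equation}
By Taylor's formula, $\Xi_\varphi\geq0$ if $\varphi$ is convex, $\Xi_\varphi=0$ if $\varphi$ is affine on $[0,2c]$, and
\begin{equation}\label{eq:Xi}
|\Xi_\varphi|\leq4\|\varphi'\|_\infty\wedge2b\|\varphi''\|_\infty .
\end{equation}
Cutting off at infinity and using the first bound, we see that \eqref{eq:sym} extends to all nonnegative $\varphi\in C^2$ with bounded derivative. In particular, mass and energy are conserved.

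The next lemma locates the energy at the scale $\sqrt t$. Its proof follows arguments in \cite{EV15} and \cite{KV15}.

\begin{lm}[Tightness]\label{lm:tight}
Let $G$ be a $\kappa$-solution. For $L>0$ and $t\geq t_1$ we have, with an absolute constant $C$,
\begin{equation}\label{eq:tail}
\int_{[2L,\infty)}xG(t,x)\dd x\leq C\int_{[L,\infty)}xG(t_1,x)\dd x+\frac{CE^2(t-t_1)}{L^2}.
\end{equation}
If moreover $\kappa=0$ or $0\in{\rm supp}\,G(t_1)$, then
\begin{equation}\label{eq:tight}
\lim_{R\to\infty}\liminf_{t\to\infty}\int_{[\sqrt t/R,\,R\sqrt t]}xG(t,x)\dd x=E .
\end{equation}
\end{lm}
\begin{proof}
Let $\varphi=L\phi(\cdot/L)$, with $\phi$ smooth and convex, $\phi=0$ on $[0,1]$ and $\phi(x)=x-\frac32$ on $[2,\infty)$. Then $\Xi_\varphi$ vanishes for $c\leq L/2$, so \eqref{eq:Xi} gives $\Xi_\varphi\leq Cbc/L^2$. Since $\kappa\|G\|\leq1$, \eqref{eq:tail} follows from \eqref{eq:sym}.

Now fix $\eps,K>0$. If $\kappa>0$, the convex test function $(1-x/\eps)_+^3$ shows that the mass in $[0,\eps]$ has a positive lower bound for $t\geq t_1$. Let $\varphi(x)=xL/(x+L)$ and $Z(t)=\int\varphi G\,\dd x$. For $j\geq0$ let $E_j$ be the energy in
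\[
I_j=(2^{-j-1}KL,2^{-j}KL]\cap(2\eps,\infty).
\]
We have $\Xi_\varphi\leq0$ everywhere, and $-\Xi_\varphi\geq C_K^{-1}2^jbc/L^2$ for $a\leq\eps$ and $b,c\in I_j$. Also $Z\leq\sum_jE_j+2\eps\|G\|+E/K$. By Cauchy-Schwarz,
\[
-Z'\geq\frac1{CL^2}\sum_j2^jE_j^2\geq\frac1{2CL^2}\Big(Z-2\eps\|G\|-\frac EK\Big)_+^2,
\]
with $C$ independent of $L$ and $t$. Hence
\[
\int_{[0,L]}xG(t,x)\dd x\leq2Z(t)\leq4\eps\|G\|+\frac{2E}K+\frac{4CL^2}{t-t_1}.
\]
Take $L=\sqrt t/R$, and let $t\to\infty$, then $R\to\infty$, and finally $\eps\to0$, $K\to\infty$. Together with \eqref{eq:tail} this gives \eqref{eq:tight}.
\end{proof}

From now on $\Phi$ is a fixed profile with energy $1$, and $G_*$ is an associated $0$-solution, so that $f_*(t,x)=t^{-1}x^{-1/2}\Phi(x/\sqrt t)$. Note that $f_*^T=f_*$.

\begin{lm}\label{lm:A}
There is a constant $A$ such that, if $g\geq0$ is nonincreasing and $g\leq f_*(t,\cdot)$ for some $t\in[1,4]$, then
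\begin{equation}\label{eq:A}
g(x)\leq A\,(x^{-1}\wedge x^{-4}).
\end{equation}
\end{lm}
\begin{proof}
With $\varphi=\exp(-x/r)$, the left hand side of \eqref{eq:profile} is at most $\frac12\|\Phi\|_1$. The right hand side is at least $(Cr)^{-1}(\int_r^{2r}\Phi\,\dd x)^2$. Thus $\int_r^{2r}\Phi\,\dd x\leq C\sqrt r$. Applying \eqref{eq:tail} to $G_*$ with $t=1$ and $t_1\to0$ gives $\int_r^{2r}\Phi\,\dd x\leq Cr^{-3}$. The claim follows by monotonicity of $g$.
\end{proof}

\section{A comparison principle}\label{sec:comparison}
In this section $G$ is a $\kappa$-solution. The barrier $g\geq0$ is a continuous, compactly supported function on $[t_1,t_2]\times[0,\infty)$, which is uniformly Lipschitz in $t$.

\subsection{Splitting of the collision operator}
At each time we set
\[
m:=f\wedge g,\qquad e:=g-m=(g-f)_+,\qquad H:=G-\sqrt x\,m\geq0 .
\]
The absolutely continuous part of $H$ vanishes on $\{e>0\}$. We define measures $\nu_1$ on $[0,\infty)$ and $\nu_2$ on $\{0\leq a\leq b,\ b>0\}$ as follows. If $\kappa>0$, then $\nu_1=\kappa H$, and $\sqrt b\,\nu_2$ is the image of $\frac\kappa2H\otimes H$ under $(y,z)\mapsto(y\wedge z,y\vee z)$, restricted to $b>0$. If $\kappa=0$, then $\nu_1=\delta_0$ and $\sqrt b\,\nu_2=\delta_0\otimes H$ on $b>0$. In both cases
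\begin{equation}\label{eq:nu}
\|\nu_1\|\leq1,\qquad\int a\,\dd\nu_1\leq\mu,\qquad\int\sqrt b\,\dd\nu_2\leq\|G\| .
\end{equation}
For $0\leq a\leq b$ and $s=b-a$ we introduce the operators
\begin{align*}
L_{ab}v(x)&:=w_a\big(x\wedge(a+b-x)\big)\big[v(x)+v(a+b-x)\big]\\
&\qquad+w_a(x)\big[v(x+s)-v(x)\big]+w_a(x-s)\big[v(x-s)-v(x)\big],\\
Q_a(v)(x)&:=\int_0^\infty w_a(x\wedge y\wedge y')\big[\tfrac12v(y)v(y')-v(x)v(y)\big]\dd y\\
&\qquad+\int_0^\infty w_a(x\wedge y\wedge y'')\big[v(y)v(y'')+v(x)v(y'')-v(x)v(y)\big]\dd y,
\end{align*}
where $y'=x+a-y$ and $y''=x+y-a$. Note that $Q_0=Q$. For $\sigma>0$ we further set
\begin{gather*}
\cA^\sigma v(x):=\int_{\{b<\sigma\}}\Delta_v(x,b-a)\,\dd\nu_2,\qquad\cL^\sigma v:=\int_{\{b\geq\sigma\}}L_{ab}v\,\dd\nu_2,\\
\cN:=\int Q_a(m)\,\dd\nu_1+\kappa\,\cC(m).
\end{gather*}
Finally, the gain term is $p[u]:=\frac\kappa2\iint Wu_2u_3u_4\,\dd x_3\dd x_4$ if $\kappa>0$, and $p[u]:=\Gamma(u)$ if $\kappa=0$.

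The following sign property is the reason for using convex barriers.
\begin{lm}\label{lm:sign}
If $v\geq0$ is convex and nonincreasing, then $L_{ab}v(x)\geq0$ for $x>b$, and $L_{ab}v(x)\geq w_a(x)v(2b)$ for $0<x<b$.
\end{lm}
\begin{proof}
For $x>b$ we have $w_a(x)=w_a(x-s)=1$, so $L_{ab}v(x)\geq\Delta_v(x,s)\geq0$. For $x<b$ the first weight equals $w_a(x)$ and the third term is nonnegative, so $L_{ab}v(x)\geq w_a(x)v(x+s)$.
\end{proof}

\begin{lm}\label{lm:split}
Let $u=u(t,x)$ be bounded and measurable, supported in $\sigma\leq x\leq1/\sigma$, with $0\leq u\leq(f-g)_+$. For all nonnegative $\varphi\in C^2_c((2\sigma,\infty))$, extended by zero to $\mathbb R$, we have
\[
\frac\dd{\dd t}\int\varphi G\,\dd x\geq\int\frac{\cA^\sigma\varphi}{\sqrt x}\,G\,\dd x+\int\varphi\,\big(\cL^\sigma m+\cN+p[u]\big)\dd x-C_\sigma\int\varphi H\,\dd x,
\]
with $C_\sigma$ independent of $\varphi$ and $t$. The functions $\cL^\sigma m$, $\cN$ and $p[u]$ are bounded.
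\end{lm}
\begin{proof}
Let $\kappa>0$. We insert $G=\sqrt x\,m+H$ in the weak formulation and expand.

Consider first the part in which at least two variables are distributed according to $H$ and lie in $[0,\sigma)$. We symmetrize this part. By the choice of $\varphi$, here $\Xi_\varphi=\Delta_\varphi(c,b-a)/\sqrt{bc}$, and this vanishes unless $c>\sigma$. This part therefore equals $\int x^{-1/2}\cA^\sigma\varphi\,G\,\dd x$.

In the remaining part the kernel, multiplied by the factors $\sqrt{x_i}$ that accompany $m$, is bounded. The four terms $\varphi_i$ can thus be integrated separately. Those in which $\varphi$ is evaluated at a variable distributed according to $H$ are bounded by $C_\sigma\int\varphi H\,\dd x$. The term with $\varphi_4$ and three factors $H$ is at least $\int\varphi\,p[u]\,\dd x$, because $H\geq\sqrt x\,u$.

In all other terms we take the argument of $\varphi$ as a variable of integration and call it $x_1$. With $h=H/\sqrt x$, we recover the corresponding monomials of \eqref{eq:C} for $f=m+h$. Here $Wh(a)$ stands for $(W/\sqrt a)H(a)$, so atoms at $a=0$ carry the weight $w_0$. Up to the exchange of $x_3$ and $x_4$, the monomials are those of $\cC(m)$, together with
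\begin{gather*}
h_2(m_3m_4-2m_1m_3)+2h_3(m_2m_4+m_1m_4-m_1m_2),\\
h_3h_4(m_1+m_2)+2h_2h_3(m_4-m_1).
\end{gather*}
After integration against $\frac\kappa2W$, the first line gives $\int Q_a(m)\dd\nu_1$. The second line, symmetrized in the two arguments of $h$, gives $\cL^\sigma m$.

For $\kappa=0$ the computation is the same, with one variable frozen at the origin (cf.~\eqref{eq:sym}). The terms with no, one and two factors $H$ then produce $Q(m)$, $\cL^\sigma m$ and $\Gamma(u)$ respectively. Boundedness follows from $0\leq m\leq g$ and \eqref{eq:nu}.
\end{proof}

\begin{lm}\label{lm:N}
We have
\begin{equation}\label{eq:N1}
\cN\geq-\sqrt x\,g\,\big(3\|g\|_2+\kappa\|g\|_1^2\big).
\end{equation}
If $g$ is nonincreasing in $x$, then with $\bar w(x):=\int w_a(x)\dd\nu_1$ we also have
\begin{equation}\label{eq:N2}
\cN\geq\bar w\,\big(Q(g)-3\|g\|_\infty\|e\|_1\big)-\sqrt x\,\big(4\sqrt\mu\,\|g\|_\infty^2+\mu\|g\|_\infty\|g\|_1^2\big).
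\end{equation}
\end{lm}
\begin{proof}
Since $W\leq\sqrt x$, we have $\cC(m)\geq-\sqrt x\,g\|g\|_1^2$. After a shift of $y$ in the term $m(x)m(y'')$, the coefficient of $m(x)m(y)$ in $Q_a(m)$ is
\[
w_a\big(x\wedge y\wedge(y+a-x)\big)-w_a(x\wedge y\wedge y'')-w_a(x\wedge y\wedge y').
\]
This is at least $-w_a(x)(\mathbf 1_{\{y\leq x\}}+\mathbf 1_{\{y\leq x+a\}})$, since the first weight equals $w_a(x)$ for $y>x$. Dropping the other terms, which are nonnegative, and using Cauchy-Schwarz and $w_a(x)\sqrt{x+a}\leq\sqrt{2x}$, we get \eqref{eq:N1}.

For \eqref{eq:N2} we keep the other terms where both arguments exceed $a$. Thus
\[
\frac{Q_a(m)}{w_a(x)}\geq\frac12\int_{a\wedge x}^xm(y)m(y')\dd y+\int_{2a}^\infty m(y)m(y'')\dd y-2g(x)\int_0^xg\,\dd y-a\|g\|_\infty^2 .
\]
Replacing $m$ by $g$ in the first two integrals costs at most $3\|g\|_\infty\|e\|_1$. Since $g$ is nonincreasing, we have $\|g-g(\cdot+a)\|_1\leq a\|g\|_\infty$ and $g(y'')\geq g(x+y)$. The two resulting integrals therefore add up to at least $\Gamma(g)-3a\|g\|_\infty^2$. It remains to integrate with respect to $\nu_1$, using $a\,w_a(x)\leq\sqrt{ax}$ and \eqref{eq:nu}.
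\end{proof}

\subsection{An energy inequality}
\begin{df}
Let $S=S(t,x)$ be measurable. The pair $(g,S)$ is {\em admissible} for $G$ if there is a constant $C$ such that, for all $t$, all $a\leq b$ and almost all $x$,
\[
L_{ab}g\geq-C\sqrt b,\qquad|S|\leq Cg,\qquad\int L_{ab}g\,\dd\nu_2\geq\sqrt x\,S .
\]
\end{df}
By Lemma \ref{lm:sign}, $(g,0)$ is admissible if $g$ is convex and nonincreasing in $x$.

\begin{pr}\label{pr:energy}
Let $(g,S)$ be admissible, let $u$ be as in Lemma \ref{lm:split} for some $\sigma$, and set $Y(t):=\frac12\int\sqrt x\,e^2\dd x$. For $t_1\leq t'\leq t''\leq t_2$ we then have
\begin{equation}\label{eq:energy}
Y(t'')-Y(t')\leq\int_{t'}^{t''}\Big[CY+\int e\,\big(\sqrt x\,(g_t-S)-\cN-p[u]\big)\dd x\Big]\dd t .
\end{equation}
\end{pr}
The proof uses a commutator estimate in the manner of DiPerna and Lions \cite{DL89}, and the ground state substitution for nonlocal quadratic forms (see e.g.~\cite{FS08}).
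\begin{proof}
Let $\zeta$ be smooth and nondecreasing, with $\zeta=0$ on $[0,r]$ and $\zeta=1$ on $[2r,\infty)$. Let $\eps,\sigma<r/4$ be small and let $\phi_\eps$ be a standard mollifier supported in $(-\eps,\eps)$. Set $f_\eps=x^{-1/2}(\phi_\eps*G)$ and $e_\eps=(g-f_\eps)_+$. By Lebesgue's differentiation theorem, $e_\eps\to e$ almost everywhere at each time. For $x\geq r$, Lemma \ref{lm:split} with $\varphi=\phi_\eps(x-\cdot)$ gives
\begin{equation}\label{eq:moll}
\sqrt x\,\partial_tf_\eps\geq\cA^\sigma f_\eps+\cA^\sigma c_\eps+\phi_\eps*\big(\cL^\sigma m+\cN+p[u]\big)-C_\sigma\,\phi_\eps*H,
\end{equation}
where $c_\eps(x)=\int\phi_\eps(x-y)(y^{-1/2}-x^{-1/2})G(y)\dd y$. We insert this in
\[
\frac\dd{\dd t}\,\frac12\int\zeta^2\sqrt x\,e_\eps^2\,\dd x=\int\zeta^2e_\eps\sqrt x\,(g_t-\partial_tf_\eps)\,\dd x,
\]
and we let $\eps$, $\sigma$ and $r$ tend to zero, in this order.

{\em Step 1: the limit $\eps\to0$.} The norms of $c_\eps$ and $\partial_xc_\eps$ in $L^1(r/2,\infty)$ are bounded by $C_r\eps$ and $C_r$ respectively. Hence, by \eqref{eq:nu},
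\[
\|\cA^\sigma c_\eps\|_{L^1(r,\infty)}\leq C_r\int(\eps\wedge b)\,\dd\nu_2\leq C_r\sqrt\eps .
\]
Next, $f_\eps\geq g-e_\eps$, with equality where $e_\eps>0$. For $b<\sigma$ and $x\geq r$ we also have $\Delta_g(x,b-a)=L_{ab}g(x)$. With all second differences taken at $(x,b-a)$, it follows that
\[
-e_\eps\Delta_{f_\eps}\leq e_\eps\Delta_{e_\eps}-e_\eps\Delta_g\leq\tfrac12\Delta_{e_\eps^2}+C\sqrt b\,e_\eps .
\]
Moving the second difference onto $\zeta^2$, we obtain
\[
-\int\zeta^2e_\eps\,\cA^\sigma f_\eps\,\dd x\leq C_r\int_{\{b<\sigma\}}\sqrt b\,\dd\nu_2=:o_\sigma(t).
\]
The function $o_\sigma$ tends to zero boundedly as $\sigma\to0$. Furthermore, $e_\eps\,(\phi_\eps*H)\leq\sqrt x\,e_\eps f_\eps\leq\sqrt x\,g^2$, and this product tends to zero almost everywhere. The last term in \eqref{eq:moll} therefore disappears in the limit. The other terms converge by dominated convergence, and so
\begin{equation}\label{eq:step1}
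\Big[\frac12\int\zeta^2\sqrt x\,e^2\dd x\Big]_{t'}^{t''}\leq\int_{t'}^{t''}\Big[o_\sigma+\int\zeta^2e\,\big(\sqrt x\,g_t-\cL^\sigma m-\cN-p[u]\big)\dd x\Big]\dd t .
\end{equation}

{\em Step 2: the term $\cL^\sigma m$.} We can write $L_{ab}v(x)=\int v(y)J(x,\dd y)-d(x)v(x)$. Here $d$ is bounded, $J(x,\cdot)$ consists of atoms of size at most one at $a+b-x$ and $x\pm s$, and the measure $J(x,\dd y)\dd x$ is symmetric. By the shape of $\zeta$,
\[
\iint(\zeta(x)-\zeta(y))^2J(x,\dd y)\dd x\leq C(b\wedge r)\leq C\sqrt{br}.
\]
Write $\zeta e=\theta g$, with $\theta=0$ where $g=0$. Symmetry and the inequality $2\theta(x)\theta(y)\leq\theta(x)^2+\theta(y)^2$ give
\begin{align*}
\int\zeta^2e\,L_{ab}e\,\dd x&=\int\theta g\,L_{ab}(\theta g)\,\dd x+\frac12\iint(\zeta(x)-\zeta(y))^2e(x)e(y)J(x,\dd y)\dd x\\
&\leq\int\theta^2g\,L_{ab}g\,\dd x+C\sqrt{br}.
\end{align*}
Since $m=g-e$, integration with respect to $\nu_2$ yields
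\[
-\int\zeta^2e\,\cL^\sigma m\,\dd x\leq-\int\zeta^2e\,\Big(1-\frac eg\Big)\cL^\sigma g\,\dd x+C\sqrt r,
\]
with $C$ independent of $\sigma$ and $r$.

By admissibility, $\cL^\sigma g\geq-C$ and $\lim_{\sigma\to0}\cL^\sigma g\geq\sqrt x\,S$. We can thus let $\sigma\to0$ in \eqref{eq:step1} by Fatou's lemma. Using $\int\sqrt x\,e^2|S|/g\,\dd x\leq CY$ and letting $r\to0$, we arrive at \eqref{eq:energy}.
\end{proof}

\begin{cor}[Comparison]\label{cor:comp}
In the setting of Proposition \ref{pr:energy}, suppose that there is $\eta>0$ such that
\[
\sqrt x\,(g_t-S)\leq\cN+p[u]\quad\text{on }\{g>0\},\text{ at almost all times at which }\|e\|_1\leq\eta .
\]
If $f\geq g$ at time $t_1$, then $f\geq g$ at every time in $[t_1,t_2]$.
\end{cor}
\begin{proof}
The integrand in \eqref{eq:energy} is bounded, and $\|e\|_1^2\leq CY$ by Cauchy-Schwarz. So there is $\tau>0$ such that $Y(t')=0$ implies $\|e\|_1\leq\eta$ on $[t',t'+\tau]$. Gronwall's lemma gives $Y=0$ on this interval, and we iterate.
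\end{proof}

Set $V(g):=x^{-1/2}Q(g)$, so that \eqref{eq:Q} reads $\partial_tf=V(f)$. For nonincreasing $g\geq0$ we have
\begin{equation}\label{eq:Qbounds}
|Q(g)|\leq2\|g\|_2^2\qquad\text{and}\qquad Q(g)(x)\geq\|g\|_2^2-3x\|g\|_\infty^2 .
\end{equation}
We next show that strict convex subsolutions of the quadratic equation are also barriers for the cubic one, provided that $\mu$ is small.

\begin{pr}\label{pr:barrier}
Let $B$ be larger than an absolute constant, and let $\mu\leq B^{-13}$. Let $(g,S)$ be admissible, with $S\geq0$ and $g$ convex and nonincreasing in $x$. Suppose that at all times
\begin{gather}
\|g\|_\infty,\ \|g\|_1,\ \|g_t\|_\infty\leq B,\qquad\|g\|_2^2\geq B^{-1},\label{eq:B1}\\
g_t\leq V(g)+S-B^{-1}\quad\text{on }\{g>0\}\cap\{x\geq B^{-6}\}.\label{eq:B2}
\end{gather}
If $f\geq g$ at time $t_1$, then $f\geq g$ on $[t_1,t_2]$.
\end{pr}
\begin{proof}
By \eqref{eq:nu} and $m\leq B$ we have
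\begin{equation}\label{eq:reservoir}
\nu_1([0,B^{-6}])\geq1-2\mu B^6\geq\tfrac12 .
\end{equation}
We apply Corollary \ref{cor:comp} with $u=0$ and $\eta=B^{-6}$. For $x\leq B^{-6}$ we have $\bar w\geq\frac12B^3\sqrt x$. Then \eqref{eq:N2} and \eqref{eq:Qbounds} give $x^{-1/2}\cN\geq\frac14B^2-1\geq g_t$. For $x\geq B^{-6}$ we have $0\leq1-\bar w\leq2\mu B^6$ and $|Q(g)|\leq2B^2$, so that
\[
x^{-1/2}\cN\geq V(g)-4\mu B^{11}-3B^4\eta-4\sqrt\mu B^2-\mu B^3\geq V(g)-B^{-1}.\qedhere
\]
\end{proof}

\subsection{Lower bounds for weak solutions}
\begin{lm}\label{lm:seed}
Suppose that $G(t_1)$ is not singular, and let $\lambda>0$. Then for all sufficiently large $t$
\[
f(t,x)\geq\frac1{4t\sqrt\lambda}\,\gamma_1\Big(\frac x\lambda\Big).
\]
\end{lm}
\begin{proof}
{\em Step 1.} Take $g=\gamma_b$, with $b$ so large that $f(t_1)\wedge g\neq0$. Then $Y(t_1)<\frac12\int\sqrt x\,g^2\dd x$. By \eqref{eq:energy} this inequality persists for a short time, and during that time $f(t)\neq0$.

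{\em Step 2.} Let $u_n:=\frac1n\mathbf 1_{\{f\geq2/n\}}\mathbf 1_{[1/n,n]}(x)$. Call an interval $[\alpha,\beta]$, $0\leq\alpha<\beta$, {\em good} if there are $n$, $c_0>0$ and a bounded set of times $\mathcal T$ of positive measure such that $p[u_n]\geq c_0\sqrt x$ on $\mathcal T\times[\alpha,\beta]$. Set $\psi=\gamma_\beta$ if $\alpha=0$, and $\psi=((x-\alpha)(\beta-x))_+^2$ otherwise. We claim that, for a good interval, $f(t)\geq\vartheta(t)\psi$, where $\vartheta$ is continuous and is positive for all large $t$.

First, $L_{ab}\psi\geq-C\sqrt{bx}\,\psi$. For $\alpha=0$ this is Lemma \ref{lm:sign}. For $\alpha>0$ we always have $L_{ab}\psi\geq-2\psi$, so only small $b$ and $x\in(\alpha,\beta)$ matter. In that case $L_{ab}\psi=\Delta_\psi(x,b-a)$, which is nonnegative near the endpoints and at least $-Cb^2$ elsewhere.

Thus $g=\vartheta(t)\psi$ and $S=-C\|G\|g$ form an admissible pair. Let $\vartheta'=-\Lambda\vartheta+\eps\mathbf 1_{\mathcal T}$, with $\vartheta=0$ at the initial time. If $\Lambda$ is large and $\eps$ is small, then $g\leq\frac1n$, so that $u_n\leq(f-g)_+$. By \eqref{eq:N1}, Corollary \ref{cor:comp} applies and proves the claim.

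{\em Step 3.} We show that there are arbitrarily long good intervals $[0,\beta]$.

Let $\kappa>0$. Then $p[u_n]\geq\frac\kappa2\sqrt{x\wedge n^{-1}}\,q_n$, with the continuous function
\[
q_n(x)=\iint u_n(y)u_n(z)u_n(y+z-x)\,\dd y\dd z .
\]
If $f(t)\neq0$, then $\int q_nu_n\,\dd x=\|u_n*u_n\|_2^2>0$ for large $n$, so $q_n$ is positive on some interval in $(0,\infty)$. We may restrict $\alpha,\beta,c_0$ to rational values, so Step 1 yields a good interval.

Now suppose that $f$ has a positive lower bound on $[\alpha,\beta]\subset(0,\infty)$ during some time interval. Then every compact interval in $(2\alpha-\beta,2\beta-\alpha)\cap[0,\infty)$ is good. Alternating this observation with Step 2 proves the assertion.

For $\kappa=0$ the argument is the same. The function $\Gamma(u_n)$ is continuous, and $\Gamma(u_n)(0)=\|u_n\|_2^2$, so some $[0,\beta]$ is good. By Step 2, $[0,\frac32\beta]$ is then good as well.

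{\em Step 4.} By Steps 2 and 3, at some time $f$ has a positive lower bound on $(0,\lambda)$. From that time on we use the barrier $g=\vartheta(t)\gamma_1(x/\lambda)$, with $\vartheta(t)=(2\sqrt\lambda\,(t+t_*))^{-1}$ and $t_*$ large. We have
\[
3\|g\|_2+\kappa\|g\|_1^2=\sqrt{3\lambda/2}\,\vartheta+\tfrac19\kappa\lambda^2\vartheta^2\leq2\sqrt\lambda\,\vartheta=-\vartheta'/\vartheta .
\]
By \eqref{eq:N1} and Corollary \ref{cor:comp} we get $f\geq g$, and the lemma follows for $t\geq t_*$.
\end{proof}

We also need a version of the spreading of positivity that is uniform over solutions.

\begin{lm}\label{lm:spread}
Given $\theta,\ell,L>0$, there are $\tau\in(0,\frac12)$ and $\theta',\mu_0>0$ with the following property. If $\mu\leq\mu_0$ and $f(t_1)\geq\theta\gamma_\ell$, then $f(t_1+\tau)\geq\theta'\gamma_L$.
\end{lm}
\begin{proof}
By iteration it suffices to treat $L=\frac32\ell$, with $\tau$ arbitrarily small. Let $g_0=\theta\gamma_\ell$ and $\Lambda=2\|g_0\|_2$. On $[0,L]$ we have $Q(g_0)+\Lambda\sqrt x\,g_0\geq\Gamma(g_0)\geq2c_0>0$. Set
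\[
g(t_1+s)=(1-\Lambda s)g_0+\eps s\gamma_L,\qquad 0\leq s\leq\tau .
\]
Since $\|Q(g)-Q(g_0)\|_\infty\leq C\tau$, for small $\tau$ we have $V(g)\geq-\Lambda g_0+c_0L^{-1/2}$ on $(0,L]$. Proposition \ref{pr:barrier} applies with $S=0$, $\eps$ small and $B$ large.
\end{proof}

\section{An invariant cone}\label{sec:cone}
The following result allows us to construct subsolutions without leaving $\cK$.

\begin{pr}\label{pr:cone}
Let $g=\int\gamma_b\,\rho(\dd b)$, where $\rho\geq0$ is finite and compactly supported in $(0,\infty)$. Then $V(g)+2\|g\|_2\,g\in\cK$.
\end{pr}
Write $F_a(x)=\int_0^x\gamma_a\,\dd y$ and $C_{ab}(x)=\int_0^\infty\gamma_a(y)\gamma_b(x+y)\dd y$, and let $*$ denote convolution on the half line. Then $Q(g)=\frac12\iint P_{ab}\,\rho(\dd a)\rho(\dd b)$, with
\[
P_{ab}:=\gamma_a*\gamma_b+C_{ab}+C_{ba}-2\gamma_aF_b-2\gamma_bF_a .
\]
\begin{lm}\label{lm:cone}
Let $0<a\leq b$. On each of the intervals $(0,a)$, $(a,b)$ and $(b,\infty)$, the function $x^{-1/2}P_{ab}$ is convex as a function of $k=\sqrt x$.
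\end{lm}
\begin{proof}
We have $\partial_k^2(x^{-1/2}P)=4x^{-3/2}\cD P$, where
\[
\cD P:=x^2P''-\tfrac12xP'+\tfrac12P,\qquad\cD x^n=(n-\tfrac12)(n-1)x^n .
\]
We must show that $\cD P_{ab}\geq0$. Note that $\cD P\geq0$ whenever $P$ is nonnegative, nonincreasing and convex.

{\em The case $x>b$.} Here $P_{ab}=\int_0^a\gamma_a(y)\gamma_b(x-y)\dd y$, which has these three properties.

{\em The case $a<x<b$.} Here $P_{ab}=\int_0^a\gamma_a(y)\Delta_{\gamma_b}(x,y)\dd y$. Write $\gamma_b=\sqrt b-\sqrt x+v$, with $v=(\sqrt x-\sqrt b)_+$. Then
\[
P_{ab}=\frac14\int_0^a\gamma_a(y)\int_{-y}^y\frac{y-|z|}{(x+z)^{3/2}}\,\dd z\,\dd y+\int_b^\infty\gamma_a(z-x)v(z)\,\dd z .
\]
The first term again has the three properties. Since $\gamma_a$ is convex, the second term is a positive superposition of the functions $P^c(x)=\int_b^\infty(c+x-z)_+v(z)\dd z$ with $c\in(0,a]$. As $v$ is nondecreasing and $c<x<b$,
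\[
(P^c)'(x)=\int_x^{x+c}v\,\dd z\leq c\,v(x+c)\leq x\,(P^c)''(x).
\]
Hence $\cD P^c\geq0$.

{\em The case $x<a$.} Let $\alpha=\sqrt a$ and $\beta=\sqrt b$. Direct integration gives
\[
\gamma_a*\gamma_b-2\gamma_aF_b-2\gamma_bF_a=-3\alpha\beta x+\tfrac83(\alpha+\beta)x^{3/2}-\big(\tfrac83-\tfrac\pi8\big)x^2 .
\]
By homogeneity we may take $x=1$, so that $\alpha,\beta>1$. Since $C_{ab}$ and $C_{ba}$ are nonnegative and nonincreasing,
\begin{equation}\label{eq:DP}
\cD P_{ab}(1)\geq\tfrac43(\alpha+\beta)-4+\tfrac{3\pi}{16}+C_{ab}''(1)+C_{ba}''(1).
\end{equation}
On $(1,\infty)$ the measure $\gamma_b''$ has mass $-\gamma_b'(1)=\frac12$, and $\int_{(1,\infty)}(z-1)\gamma_b''(\dd z)=\gamma_b(1)=\beta-1$. By Cauchy-Schwarz,
\[
C_{ab}''(1)\geq\int_{(1,\infty)}\big(\alpha-\sqrt{z-1}\big)\gamma_b''(\dd z)\geq\frac\alpha2-\sqrt{\frac{\beta-1}2}.
\]
The same holds with $a$ and $b$ exchanged. We insert this in \eqref{eq:DP} and use $\sqrt{z/2}\leq\frac{11}6z+\frac3{44}$, with $z=\alpha-1$ and $z=\beta-1$. This gives
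\[
\cD P_{ab}(1)\geq\tfrac{11}3-\tfrac3{22}-4+\tfrac{3\pi}{16}=\tfrac{3\pi}{16}-\tfrac{31}{66}>0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:cone}]
The functions $\gamma_a*\gamma_b$, $C_{ab}$, $C_{ba}$, $F_a$ and $F_b$ are $C^1$ on $(0,\infty)$. Therefore
\[
x^{-1/2}P_{ab}+2a^{-1/2}F_b(a)\,\gamma_a+2b^{-1/2}F_a(b)\,\gamma_b
\]
is $C^1$, since the added terms cancel the kinks at $a$ and $b$. It vanishes for $x\geq a+b$, so by Lemma \ref{lm:cone} it belongs to $\cK$. Integrating against $\frac12\rho\otimes\rho$, we find that
\[
V(g)+\int\Big(\frac2{\sqrt a}\int_0^ag\,\dd y\Big)\gamma_a\,\rho(\dd a)\in\cK .
\]
The factor in brackets is at most $2\|g\|_2$, which gives the result.
\end{proof}

\section{Convergence to self-similarity}\label{sec:convergence}
\subsection{The energy of common minorants}
For a $\kappa$-solution $G$ and $t>0$ we define
\[
\cK_G(t):=\big\{g\in\cK\,:\,g\leq f(t,\cdot)\wedge f_*(t,\cdot)\big\},\qquad\cE_G(t):=\sup_{g\in\cK_G(t)}E[g]\in[0,1].
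\]
Since $f_*^T=f_*$, we have $\cE_{G^T}(t)=\cE_G(Tt)$. In this subsection, constants $C$ depend only on the constant $A$ of Lemma \ref{lm:A}.

\begin{pr}[Almost monotonicity]\label{pr:mono}
For every $\kappa$-solution $G$ and all times $t'\geq t>0$ at which it is defined,
\[
\cE_G(t')\geq\cE_G(t)-C\big(\mu/\sqrt t\big)^{1/91}.
\]
\end{pr}

\begin{pr}[Strict gain]\label{pr:gain}
Given $R\geq1$ and $d,c_1\in(0,1)$, there are $c_2,\mu_0>0$ with the following property. Suppose that $\mu\leq\mu_0$, and that some $g\in\cK_G(1)$ satisfies $g(2R)\geq c_1$. Suppose also that, for all $t\in[1,4]$, both $G(t)$ and $G_*(t)$ have energy at least $d+\sup_{[1,4]}\cE_G$ in $[1/R,R]$. Then $\cE_G(4)\geq\cE_G(1)+c_2$.
\end{pr}

Both results are obtained from a truncated Euler scheme for \eqref{eq:Q}. For $v=\int\gamma_b\,\rho(\dd b)\in\cK$ we set $\Pi_\delta v:=\int_{[\delta,\infty)}\gamma_b\,\rho(\dd b)\in\cK$. This function lies below $v$, equals $v$ on $[\delta,\infty)$, and is affine in $\sqrt x$ on $[0,\delta]$. In particular
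\begin{equation}\label{eq:Pi}
\|\Pi_\delta v\|_\infty\leq2v(\delta/4).
\end{equation}

\begin{proof}[Proof of Proposition \ref{pr:mono}]
We will show that, if $\delta$ is small and $\mu\leq\delta^{91}$, then
\begin{equation}\label{eq:epoch}
\cE_G(t)\geq\cE_G(1)-C\delta\qquad\text{for }t\in[1,4].
\end{equation}
Since $\cE_G\leq1$, this implies $\cE_G(t)\geq\cE_G(1)-C\mu^{1/91}$ on $[1,4]$ for every $\mu\geq0$. The proposition follows by applying this to $G^{4^nt}$, $n\geq0$, and summing a geometric series.

Choose $\bar g\in\cK_G(1)$ with $E[\bar g]\geq\cE_G(1)-\delta$, and let $g_0=(\Pi_\delta\bar g-A\delta^4)_+$. By \eqref{eq:A}, $g_0$ vanishes on $[1/\delta,\infty)$, and $E[g_0]\geq\cE_G(1)-C\delta$. We may assume that $E[g_0]\geq C_0\delta$ for a large constant $C_0$, since otherwise \eqref{eq:epoch} is trivial. Let $t_j=1+j\tau$, where $3/\tau$ is an integer and $\tau$ is small depending on $\delta$. We construct functions $g_j$ such that
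\begin{equation}\label{eq:ind}
g_j\in\cK_G(t_j),\qquad g_j=\Pi_\delta g_j,\qquad g_j=0\text{ on }[1/\delta,\infty),\qquad E[g_j]\geq\delta .
\end{equation}
By \eqref{eq:A}, the first and last properties force $g_j(\delta)>0$. Taking the positive part in the definition of $g_j$ thus has no effect on $[0,\delta]$. This gives the second property, both for $g_0$ and in the step below.

Suppose that $g_j$ is given. By \eqref{eq:A} and \eqref{eq:Pi},
\[
\|g_j\|_\infty\leq C/\delta,\qquad\|g_j\|_1\leq C|\log\delta|,\qquad\|g_j\|_2^2\leq C/\delta .
\]
By Cauchy-Schwarz and \eqref{eq:ind} we also have $\|g_j\|_2^2\geq4\delta^6$. Let $\Lambda=2\|g_j\|_2$ and $v=V(g_j)+\Lambda g_j$. Then $v\in\cK$ by Proposition \ref{pr:cone}, and $v$ vanishes on $[2/\delta,\infty)$. On $(0,\delta]$, \eqref{eq:Qbounds} gives $v\leq C\delta^{-1}x^{-1/2}$, so that
\begin{equation}\label{eq:v}
\|\Pi_\delta v\|_\infty\leq C\delta^{-3/2}\qquad\text{and}\qquad E[v-\Pi_\delta v]\leq C\delta .
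\end{equation}
For $x\geq1/\delta$ and small $\delta$ we have
\begin{equation}\label{eq:vtail}
v(x)\leq2x^{-1/2}\|g_j\|_1\,g_j(x/2)\leq\delta^4 .
\end{equation}
For $s\in[0,\tau]$ we now define
\begin{equation}\label{eq:euler}
g(t_j+s):=\big((1-\Lambda s)g_j+s\,\Pi_\delta v+sS-s\delta^4\big)_+,\qquad g_{j+1}:=g(t_{j+1}).
\end{equation}
In the present proof $S=0$. These functions are in $\cK$, and by \eqref{eq:vtail} they vanish on $[1/\delta,\infty)$. Since $E[V(g_j)]=\int xQ(g_j)\dd x=0$, \eqref{eq:v} gives
\begin{equation}\label{eq:Estep}
\begin{split}
E[g(t_j+s)]&\geq E[g_j]+s\big(E[S]-C\delta-\delta^4(2/\delta)^{5/2}\big)\\&\geq E[g_j]+s\big(E[S]-C\delta\big).
\end{split}
\end{equation}

On $\{g>0\}$ we have $g_t\leq V(g_j)+S-\delta^4$. Moreover, $\|g_t\|_\infty\leq C\delta^{-3/2}$, and hence $\|Q(g)-Q(g_j)\|_\infty\leq C_\delta\tau$. For small $\tau$, conditions \eqref{eq:B1} and \eqref{eq:B2} therefore hold with $B=\delta^{-7}$, and $\mu\leq B^{-13}$. We apply Proposition \ref{pr:barrier} to both $G$ and $G_*$, and find that $g(t)\in\cK_G(t)$ on $[t_j,t_{j+1}]$.

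If $C_0$ is large, then \eqref{eq:Estep} keeps the energy above $\delta$ up to time $4$. This closes the induction, and \eqref{eq:epoch} follows by summing \eqref{eq:Estep}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:gain}]
We repeat the construction above with
\[
S:=\tfrac14c'dR^{-3/2}\,\gamma_{1/R},\qquad c':=\tfrac12c_1\exp(-12A),
\]
with $\delta$ small depending on $R$, $d$ and $c_1$, and with $\mu_0=\delta^{91}$. Since $\cK_G(1)$ is closed under maxima, we may assume that $\bar g(2R)\geq c_1$. The only new point is to check, in each step, that $(g,S)$ is admissible for $G$ and for $G_*$.

By convexity of $g_j$ and \eqref{eq:A},
\[
Q(g_j)(x)\geq\int_0^{x/2}g_j(y)\Delta_{g_j}(x,y)\dd y-2g_j(x)\int_{x/2}^xg_j\,\dd y\geq-2Ag_j(x).
\]
Thus \eqref{eq:euler} gives $g(t_j+s,2R)\geq(1-2As)g_j(2R)-s\delta^4$. For small $\delta$ and $\tau$ it follows that $g(t,2R)\geq c'$ throughout the construction. In particular $S\leq g$ and $E[g]\geq\delta$.

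Next, $E[g(t_j+s)]\leq\cE_G(t_j)+C_\delta\tau$. For small $\tau$ and for either solution, the measure $H$ therefore has energy at least $d/2$ in $[1/R,R]$. We use Lemma \ref{lm:sign}, keeping only $a\leq B^{-6}$ and $b\in[1/R,R]$. Estimate \eqref{eq:reservoir} does not rely on admissibility, and $w_a(x)\geq\sqrt x$ for $a,x\leq1$. So for $x<1/R$ we obtain
\[
\int L_{ab}g\,\dd\nu_2\geq\tfrac12\sqrt x\,c'\int_{[1/R,R]}b^{-1/2}H(b)\,\dd b\geq\tfrac14c'dR^{-3/2}\sqrt x\geq\sqrt x\,S .
\]
For $x\geq1/R$ the left hand side is nonnegative and $S=0$. Hence $(g,S)$ is admissible.

Summing \eqref{eq:Estep}, we get $\cE_G(4)\geq\cE_G(1)+3E[S]-C\delta$. Since $S$ does not depend on $\delta$, we may take $c_2=E[S]$.
\end{proof}

\subsection{End of the proof of Theorem \ref{tm:main}}
\begin{proof}[Proof of Theorem \ref{tm:main}]
We prove the theorem for our fixed profile $\Phi$, without using uniqueness. By the definition of $\kappa$-solutions and the rescaling $G\mapsto G^{\sqrt E,1}$, it suffices to prove \eqref{eq:mainQ} for a $\kappa$-solution with $E=1$ that is not singular at some time. If $g\in\cK_G(t)$, then $G-\sqrt x\,g$ and $G_*-\sqrt x\,g$ are nonnegative, and each has energy $1-E[g]$. Hence
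\[
\int x\,|G(t,x)-G_*(t,x)|\,\dd x\leq2\big(1-\cE_G(t)\big).
\]
By Proposition \ref{pr:mono}, the limit $\cE_\infty=\lim_{t\to\infty}\cE_G(t)$ exists. We have to show that $\cE_\infty=1$.

{\em Step 1: a self-similar lower bound.} By Lemma \ref{lm:seed} and self-similarity, $f_*(1,\cdot)$ has a positive lower bound on every interval $(0,L)$. Fix $c_*\in(0,\frac14]$ with $f_*(1,\cdot)\geq c_*\gamma_1$, and then fix $\lambda$ so large that $C(\kappa/\lambda)^{1/91}\leq c_*/30$, with $C$ as in Proposition \ref{pr:mono}.

By Lemma \ref{lm:seed} and \eqref{eq:scaling}, there is $T_0\geq\lambda^2$ such that $\tilde G=G^{\lambda,T_0}$ satisfies $\tilde f(1,\cdot)\geq\frac14\gamma_1$. Thus $\cE_{\tilde G}(1)\geq c_*E[\gamma_1]=c_*/15$. The energy of $\tilde G$ may be very large, but its parameter $\mu$ equals $\kappa/\lambda$, whatever the value of $T_0$. Proposition \ref{pr:mono} therefore gives
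\[
\cE_{\tilde G^t}(1)=\cE_{\tilde G}(t)\geq c_*/30\qquad\text{for all }t\geq1 .
\]
A nonincreasing function that satisfies \eqref{eq:A} and has energy at least $c_*/60$ exceeds some $c_0>0$ on $(0,c_0)$, where $c_0$ depends only on $A$ and $c_*$. Undoing the rescalings and decreasing $c_0$, we obtain
\begin{equation}\label{eq:lower}
f(t,x)\geq c_0\,t^{-5/4}\qquad\text{for }0<x<c_0\sqrt t\text{ and }t\geq T_0 .
\end{equation}

{\em Step 2: conclusion.} Suppose that $d:=\frac13(1-\cE_\infty)>0$. By \eqref{eq:lower}, the limit \eqref{eq:tight} holds for $G$. So there is $R\geq1$ such that, for all large $T$ and all $t\in[1,4]$, both $G^T(t)$ and $G_*(t)$ have energy at least $1-d$ in $[1/R,R]$. For large $T$ we also have $\sup_{[1,4]}\cE_{G^T}\leq1-2d$.

By \eqref{eq:lower} there are $\theta,\ell>0$ such that $f^T(t)\geq\theta\gamma_\ell$ for all $t\in[\frac12,1]$ and all large $T$. The parameter $\mu$ of $G^T$ tends to zero as $T\to\infty$. By Lemma \ref{lm:spread} with $L=3R$, and the lower bound on $f_*$, the set $\cK_{G^T}(1)$ thus contains a fixed positive multiple of $\gamma_{3R}$ for all large $T$.

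Proposition \ref{pr:gain} now gives $\cE_G(4T)\geq\cE_G(T)+c_2$ for all large $T$, with $c_2>0$ independent of $T$. This contradicts the existence of $\cE_\infty$.
\end{proof}

\subsection{Uniqueness and properties of the profile}
\begin{proof}[Proof of Theorem \ref{tm:unique}]
By scaling, $\Phi(\cdot/\sqrt E)$ is a profile with energy $E$. Let $\tilde\Phi$ be another one, and apply \eqref{eq:mainQ} to the associated solution. The integral there equals $\int x|\tilde\Phi(x)-\Phi(x/\sqrt E)|\dd x$ for all $t$, so it is zero. This proves uniqueness.

Write $f_*=f_*(1,\cdot)$. The function $\cE_{G_*}$ is constant in time and tends to $1$. So there are $g_n\in\cK$ with $g_n\leq f_*$ and $E[g_n]\to1$. It follows that $f_*=\sup_ng_n$ almost everywhere. Thus $f_*\in\cK$, and $f_*\leq A/x$ by \eqref{eq:A}.

It remains to prove \eqref{eq:origin}. The functions $\lambda f_*(\lambda x)$ are convex and bounded by $A/x$, so they are precompact for locally uniform convergence on $(0,\infty)$. Let $f_0$ be any limit point as $\lambda\to0$, and let $\bar A:=\limsup_{x\to0}xf_*(x)$. Then $f_0$ is convex and nonincreasing, and $f_0\leq\bar A/x$. For $\varphi\in C_c^2([0,\infty))$ we use $\varphi(\cdot/\lambda)$ in \eqref{eq:profile}. Since $\Delta_\varphi(x,y)/(xy)$ is integrable on $\{x>y>0\}$, dominated convergence gives
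\begin{equation}\label{eq:flux}
\iint_{\{x>y>0\}}f_0(x)f_0(y)\Delta_\varphi(x,y)\,\dd x\dd y=\tfrac12\|\Phi\|_1\,\varphi(0).
\end{equation}
In particular $\bar A>0$. We compare this with the identity (cf.~\cite[Rk.~3.14]{KV15})
\begin{equation}\label{eq:RJ}
\iint_{\{x>y>0\}}\frac{\Delta_\varphi(x,y)}{xy}\,\dd x\dd y=\frac{\pi^2}{12}\,\varphi(0).
\end{equation}
Taking $\varphi$ supported in $(0,\infty)$, we see that both $v=f_0$ and $v=\bar A/x$ satisfy
\begin{equation}\label{eq:stat}
\int_0^{x/2}v(y)\Delta_v(x,y)\,\dd y+\int_{x/2}^\infty v(y)v(x+y)\,\dd y-2v(x)\int_{x/2}^xv\,\dd y=0 .
\end{equation}
The left hand side is $Q(v)$, arranged as in \cite{KV16}. It is continuous in $x$, because $v$ is locally Lipschitz and $v\leq A/x$. Hence \eqref{eq:stat} holds for every $x>0$.

Choose first a limit point with $f_0(1)=\bar A$. Then $h:=\bar A/x-f_0$ is nonnegative and $h(1)=0$. Subtracting the two identities \eqref{eq:stat} at $x=1$, we get
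\[
\int_0^\infty h(b)\,L_{0b}f_0(1)\,\dd b+\Gamma(h)(1)=0 .
\]
By Lemma \ref{lm:sign}, both the integrand and $\Gamma(h)(1)$ are nonnegative. For $b>1$ we have $L_{0b}f_0(1)\geq f_0(b-1)$. So $h=0$ on $[1,2]$, and inductively on $[1,\infty)$. Then $f_0$ is strictly convex on $[1,\infty)$, so that $L_{0b}f_0(1)=\Delta_{f_0}(1,b)>0$ for $b<1$. Thus $h\equiv0$. Now \eqref{eq:flux} and \eqref{eq:RJ} give $\bar A^2=6\|\Phi\|_1/\pi^2$.

Finally, let $f_0$ be an arbitrary limit point. Both $f_0$ and its majorant $\bar A/x$ satisfy \eqref{eq:flux}. For $\varphi=(1-x/z)_+^3$ we have $\Delta_\varphi\geq0$, with strict inequality on $\{0<y<x<z\}$. Hence $f_0=\bar A/x$ on $(0,z)$ for every $z>0$, and \eqref{eq:origin} follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{DL89}
DiPerna, R.J., Lions, P.-L.; Ordinary differential equations, transport theory and Sobolev spaces; Invent.~Math.~98, 511-547 (1989)

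\bibitem{DNPZ92}
Dyachenko, S., Newell, A.C., Pushkarev, A., Zakharov, V.E.; Optical turbulence: weak turbulence, condensates and collapsing filaments in the nonlinear Schr\"odinger equation; Physica D 57, 96-160 (1992)

\bibitem{E25}
Escobedo, M.; Local classical solutions of a kinetic equation for three waves interactions in presence of a Dirac measure at the origin; arXiv:2505.00267

\bibitem{EM26}
Escobedo, M., Menegaki, A.; Global well-posedness near Rayleigh-Jeans equilibria for the cubic NLS wave kinetic equation; arXiv:2608.19483

\bibitem{EV15}
Escobedo, M., Vel\'azquez, J.J.L.; On the theory of weak turbulence for the nonlinear Schr\"odinger equation; Mem.~Amer.~Math.~Soc.~238, no.~1124 (2015)

\bibitem{FS08}
Frank, R.L., Seiringer, R.; Non-linear ground state representations and sharp Hardy inequalities; J.~Funct.~Anal.~255, 3407-3430 (2008)

\bibitem{K16}
Kierkels, A.H.M.; On a kinetic equation in weak turbulence theory for the nonlinear Schr\"odinger equation; arXiv:1606.07290

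\bibitem{KV15}
Kierkels, A.H.M., Vel\'azquez, J.J.L.; On the transfer of energy towards infinity in the theory of weak turbulence for the nonlinear Schr\"odinger equation; J.~Stat.~Phys.~159, 668-712 (2015); numbering as in arXiv:1410.2073

\bibitem{KV16}
Kierkels, A.H.M., Vel\'azquez, J.J.L.; On self-similar solutions to a kinetic equation arising in weak turbulence theory for the nonlinear Schr\"odinger equation; J.~Stat.~Phys.~163, 1350-1393 (2016)

\bibitem{L13}
Lu, X.; The Boltzmann equation for Bose-Einstein particles: condensation in finite time; J.~Stat.~Phys.~150, 1138-1176 (2013)

\bibitem{N11}
Nazarenko, S.; Wave Turbulence; Lecture Notes in Physics 825, Springer 2011

\bibitem{P92}
Pomeau, Y.; Asymptotic time behaviour of nonlinear classical field equations; Nonlinearity 5, 707-720 (1992)

\bibitem{ST26}
Staffilani, G., Tran, M.-B.; On the energy transfer toward large values of wavenumbers for solutions of 4-wave kinetic equations; SIAM J.~Math.~Anal.~58 (2026)

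\bibitem{W26}
Wang, J.; Global stability of the Kolmogorov-Zakharov spectrum for the wave kinetic equation; arXiv:2610.34359

\end{thebibliography}
\end{document}
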